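\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\title{A singly exponential Hurwitz bound for minimal varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification 14J50, 14E07}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\EE}{{\mathcal E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{setup}[thm]{}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}

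\begin{document}

\begin{abstract}
We prove that $|\Bir(X)|\le C_nK_X^n$ with $C_n=2^{17n^3(n+1)^3}$ for every smooth, or Gorenstein, minimal $n$-fold $X$ of general type. This answers a question of Hacon, McKernan and Xu for these varieties. The constant is singly exponential, whereas any constant valid for all $n$-folds of general type is at least doubly exponential. For arbitrary $X$ of general type we prove $|\Bir(X)|\le C_nm^nV(X)$, where $V(X)$ is the volume and $|mK_X|$ is any pluricanonical system defining a generically finite map.
\end{abstract}

\maketitle

\section{\bf Introduction}

The ground field is $\CC$. Let $X$ be a projective $n$-fold of general type and $V(X)$ its canonical volume. The order of $\Bir(X)$ is at most $42\,V(X)$ for curves (Hurwitz) and at most $42^2\,V(X)$ for surfaces (Xiao \cite{Xi94}, \cite{Xi95}). In higher dimension, Szab\'o \cite{Sz} found a polynomial bound for Gorenstein minimal $X$. For smooth minimal $X$, Xiao proved a linear bound for abelian subgroups \cite{Xi96} and conjectured one for the whole group \cite{Xi94}.

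Zhang \cite{Zh} sought bounds that are both effective and small. Using the Albanese map, he obtained a linear bound for a class of irregular $3$-folds, and a bound of degree $10$ for a class of $n$-folds of maximal Albanese dimension. He conjectured that $|\Bir(X)|\le c_nV(X)$ always holds. Hacon, McKernan and Xu \cite{HMX} proved this (see also Tsuji \cite{Ts00}). Their proof passes through a descending chain condition and gives no value for $c_n$, and they ask for one in \cite[Question 1.2]{HMX}. For $n\ge3$ the explicit linear bounds that we know of concern special situations, such as smooth hypersurfaces \cite{YYZ}, locally symmetric varieties \cite{AWW}, and abelian groups on $3$-folds \cite{Ab}.

No constant valid for all $X$ can be small. Esser, Totaro and Wang \cite{ETW} construct $n$-folds of volume less than $2^{-2^{n/2}}$, so $c_n>2^{2^{n/2}}$ for $n\ge3$. We show that in Xiao's original setting of smooth minimal varieties the constant is only singly exponential.

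This cannot be obtained by bounding from below the volumes of all orbifolds of general type and applying the bound to $X/G$, where $G=\Bir(X)$. Indeed, Koll\'ar's orbifolds built from the Sylvester sequence have doubly exponentially small volume (see \cite[\S1]{HMX}). One has to use the pluricanonical forms of $X$ itself.

We do so on the bundle $P$ of coframes of $X$. It carries $n$ tautological $1$-forms, which are $G$-invariant and whose poles are controlled by the pluricanonical forms of $X$. If $P/G$ is too small, the method of Angehrn--Siu \cite{AS} and Tsuji \cite{Ts07} yields a subvariety $Z$ whose quotient is small and has bounded degree. On $Z$ the invariant forms must be logarithmic, since the orbit of a worse pole would be too large (\S3). Logarithmic forms then play the role that the Albanese map plays in \cite{Zh}. They produce invariant pencils of small degree (\S4), and these show that the quotient of $Z$ was not small after all (\S5). The argument is loosely modelled on the theorems of Zassenhaus and Kazhdan--Margulis, but it is algebraic and needs no structure theory of finite groups.

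Here are the main results. We put
$$C_n=2^{17n^3(n+1)^3}.$$

\begin{thm}\label{Th1}
Let $X$ be a minimal projective $n$-fold $(n\ge2)$ of general type, and let $I$ be a positive integer such that $IK_X$ is Cartier. Then
$$|\Bir(X)|\le C_n\,I^n\,K_X^n.$$
In particular, $|\Bir(X)|\le C_nK_X^n$ if $X$ is smooth or Gorenstein.
\end{thm}

It follows from a result for all varieties of general type.

\begin{thm}\label{Th2}
Let $X$ be a smooth projective $n$-fold $(n\ge2)$ of general type such that $|mK_X|$ defines a generically finite map. Then
$$|\Bir(X)|\le C_n\,m^n\,V(X).$$
\end{thm}

By \cite{HM}, \cite{Ta} and \cite{Ts07}, there is an integer $m_n$ such that $|m_nK_X|$ is birational for every $n$-fold of general type. One may take $m_3=57$ \cite{Ch}. For varieties of maximal Albanese dimension, $|3K_X|$ is birational \cite{JLT}. Theorem \ref{Th2} thus gives the following.

\begin{cor}\label{Cor}
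Let $X$ be a smooth projective $n$-fold $(n\ge2)$ of general type.
\begin{itemize}
\item[(1)] We have $|\Bir(X)|\le C_nm_n^nV(X)$.
\item[(2)] If $n=3$, then $|\Bir(X)|\le 57^3C_3V(X)$.
\item[(3)] If $X$ has maximal Albanese dimension, then $|\Bir(X)|\le3^nC_nV(X)$.
\end{itemize}
\end{cor}

\begin{rem}
(1) Corollary \ref{Cor}(1) is a new proof of \cite[Theorem 1.1]{HMX}, without descending chain conditions or invariance of log plurigenera. It reduces \cite[Question 1.2]{HMX} to an effective bound for $m_n$, a problem in which no group appears. We do not bound $m_n$ here.

(2) The double cover $X$ of $\PP^n$ branched along the Fermat hypersurface of degree $2n+4$ is smooth, with $K_X$ ample, $K_X^n=2$ and $|\Aut(X)|\ge2\,(n+1)!\,(2n+4)^n$. So the best constant $c_n^{\rm sm}$ for smooth minimal $n$-folds satisfies
$$n\log_2n\le\log_2c_n^{\rm sm}\le17n^3(n+1)^3.$$
Hence $\log\log c_n^{\rm sm}$ has order exactly $\log n$, while $\log\log c_n$ grows at least linearly in $n$.
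\end{rem}

Our $C_n$ is surely far from optimal. We expect the lower estimate to be closer to the truth.

\begin{conj}
There is an absolute constant $c$ with $c_n^{\rm sm}\le n^{cn}$ for all $n\ge2$.
\end{conj}

\begin{setup}{\bf Terminology and Notation.}
Varieties are irreducible. \emph{Minimal} means that the singularities are terminal and $K_X$ is nef. Resolutions and modifications of a variety with a finite group action are taken equivariantly. We write snc for simple normal crossing.

For $\QQ$-divisors on a normal projective variety, $D\preceq D'$ means that $D'-D$ is $\QQ$-linearly equivalent to an effective $\QQ$-divisor.

Let $Z$ be normal and projective, with an ample $\QQ$-divisor $H$. A finite tuple $(f_i)$ of rational functions has \emph{height} $\le t$ if there is an effective $D\sim_\QQ tH$ with $D+\dv f_i\ge0$ for all $i$. We call $D$ a \emph{denominator}. A height bound passes to the normalization of any subvariety not contained in $\Supp D$. For real $t$, the conditions ``height $\le t$'' and ``$\preceq tH$'' mean that they hold for some rational number $\le t$.

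Let $\theta$ be a rational $1$-form on $Z$, and $\Gamma$ a prime divisor on a smooth model of $Z$. We denote by $\ex_\Gamma(\theta)\ge0$ the order of the pole of $\theta$ along $\Gamma$ as a rational section of $\Omega^1(\log\Gamma)$. We call $\theta$ \emph{logarithmic} if $\ex_\Gamma(\theta)=0$ for all such $\Gamma$. Equivalently, $\theta\in H^0(\Omega^1(\log B))$ for an snc divisor $B$ on some smooth projective model.
\end{setup}

\section{\bf Preliminary results}

We begin with adjunction and B\'ezout's inequality, in the form that we need.

\begin{lem}\label{adj}
Let $Z$ be a normal projective variety of dimension $k\ge1$, and $H$ an ample $\QQ$-divisor.
\begin{itemize}
\item[(1)] Suppose that $K_Z\preceq\kappa H$ and that $f$ is a nonconstant function of height $\le t$. For general $c\in\CC$, the zero divisor $Z_c$ of $f-c$ satisfies $H^{k-1}\cdot Z_c\le tH^k$. The normalization $F$ of each component of $Z_c$ satisfies $K_F\preceq(\kappa+t)H|_F$.
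\item[(2)] Suppose that $\Delta\ge0$ and $K_Z+\Delta\sim_\QQ\kappa H$. Let $F$ be the normalization of a log canonical centre of $(Z,\Delta)$, the pair being log canonical at the generic point of this centre. Then $K_F\preceq(\kappa+1)H|_F$.
\item[(3)] Suppose that $(f_1,\dots,f_k)$ has height $\le t$. On a resolution where $f=(1:f_1:\dots:f_k)$ is a morphism, put $L=f^*\OO(1)$. Then $L^i\cdot H^{k-i}\le t^iH^k$ for all $i$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Let $D$ be a denominator of $f$, and choose $\Delta\ge0$ with $K_Z+\Delta\sim_\QQ\kappa H$. The effective divisor $D_c=D+\dv(f-c)\sim_\QQ tH$ contains $Z_c$. For general $c$, each component of $Z_c$ has coefficient one in $\Delta+D_c$. Apply adjunction to $(Z,\Delta+D_c)$ and use that the different is effective.

(2) This is subadjunction. By \cite[Theorem 1.2]{FH}, $\kappa H|_F\sim_\QQ K_F+B_F+M_F$, where $B_F\ge0$ and $M_F$ is the pushforward of a nef $\QQ$-divisor on a resolution. Adding the pullback of $H$ to that nef divisor makes it big.

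(3) The divisors $L$ and $H$ are nef, and $L\preceq tH$.
\end{proof}

Next is the standard procedure for cutting down log canonical centres at two points; see \cite{AS}, \cite[\S6]{Ko97} and \cite[Theorem 2.3.5]{HMX}. One step adds a divisor of class at most $sA$ and replaces a $k$-dimensional centre $Y'$ with $(sA)^k\cdot Y'>2k^k$ by a centre of smaller dimension. The constant $3$ below leaves room for tie-breaking.

\begin{lem}\label{cut}
Let $Y$ be a projective klt variety, $A$ an ample $\QQ$-divisor, and $y_1\ne y_2$ smooth points. There are subvarieties $Y_0=Y,Y_1,\dots,Y_{l-1}$ of dimensions $k_0>\dots>k_{l-1}>0$, each containing $y_1$ or $y_2$, and effective $\QQ$-divisors $D_i\sim_\QQ b_iA$ $(0\le i\le l)$, such that:
\begin{itemize}
\item[(1)] $b_0=0$ and $b_{i+1}\le b_i+3k_i/\rho_i$, where $\rho_i=(A^{k_i}\cdot Y_i)^{1/k_i}$;
\item[(2)] $Y_i$ is a log canonical centre of $(Y,D_i)$ for $0<i<l$;
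\item[(3)] $(Y,D_l)$ is log canonical at one of the two points, has that point as a log canonical centre, and is not klt at the other point.
\end{itemize}
\end{lem}

A big $\QQ$-divisor $M$ on $Y$ is \emph{potentially birational} if the following holds: for any two distinct points outside some countable union of proper closed subsets, an effective divisor $\QQ$-linearly equivalent to $tM$, for some $t<1$, has property (3). In that case $|K_Y+\lceil M\rceil|$ is birational \cite[Lemma 2.3.4]{HMX}.

The following facts are standard; for (2) and (3) see Deligne \cite[\S3.2]{De}.

\begin{lem}\label{log}
\begin{itemize}
\item[(1)] Let $h$ be a dominant morphism under which a prime divisor $\Gamma$ dominates a prime divisor $E$, and let $e=\ord_\Gamma h^*E$. Then $\ex_\Gamma(h^*\theta)=e\cdot\ex_E(\theta)$.
\item[(2)] Logarithmic forms are closed. On a smooth projective variety, the residue divisor of a logarithmic form has zero class in $H^2(\,\cdot\,,\CC)$, and its formation commutes with pullback by dominant morphisms.
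\item[(3)] If $B$ is an snc divisor on a smooth projective variety $Z$, then
$$H^1(Z\setminus B,\CC)=H^0(Z,\Omega^1(\log B))\oplus\overline{H^0(Z,\Omega^1)}.$$
\end{itemize}
\end{lem}

The last lemma lets us avoid effective resolution in higher dimension.

\begin{lem}\label{plane}
Let $\Sigma\subset\PP^2$ be a reduced curve of degree $b$, and $\pi:\Pi'\to\PP^2$ its minimal log resolution. If $D$ is an effective $\QQ$-divisor on $\PP^2$, then every coefficient of $\pi^*D$ is at most $(b^2+1)\deg D$.
\end{lem}

\begin{proof}
Only exceptional curves need attention. Let $E$ be one, obtained by blowing up the infinitely near points $q_1,\dots,q_s$. Let $\mu_i\ge1$ be the multiplicity at $q_i$ of the strict transform of $\Sigma$.

On the $s$-th blow-up, let $\Sigma'$ be the strict transform of $\Sigma$, let $E_i^*$ be the total transform of the curve over $q_i$, and let $w_i$ be the coefficient of $E$ in $E_i^*$. Then $\mu_i=E_i^*\cdot\Sigma'\ge w_i\,E\cdot\Sigma'\ge w_i$. The strict transform of $D$ has multiplicity at most $\deg D$ at each $q_i$. So the coefficient of $E$ in $\pi^*D$ is at most $\deg D\cdot\sum\mu_i$.

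By the genus formula, the $\mu_i\ge2$ add up to at most $\sum\mu_i(\mu_i-1)\le b(b-1)$. At the first point with $\mu_i=1$, the strict transform of $\Sigma$ is smooth and has contact of order at most $b$ with each exceptional curve. After at most $b$ further blow-ups it meets only one exceptional curve there, transversally. Hence $\sum\mu_i\le b^2$.
\end{proof}

\section{\bf Invariant forms on varieties with small quotient}

This section contains the main step. It matters that the threshold in (iii) is polynomial in $d$.

\begin{prop}\label{key}
Let $Z$ be a normal projective variety of dimension $k\ge1$, $H$ an ample $\QQ$-divisor, and $G\le\Bir(Z)$ a finite group. Let $\lambda,d>0$ satisfy the following conditions:
\begin{itemize}
\item[(i)] $K_Z\preceq\lambda H$ and $\lambda^kH^k\le d\,|G|$;
\item[(ii)] there is a tuple $(f_1,\dots,f_k)$ of algebraically independent $G$-invariant functions of height $\le\lambda$;
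\item[(iii)] $\lambda>10(k+2)^2d^3$.
\end{itemize}
Let $\theta=\sum_ju_j\,dx_j$ be a $G$-invariant $1$-form such that the tuple of all $u_j$ and $x_j$ has height $\le1$. Then $\theta$ is logarithmic.
\end{prop}

\begin{proof}
Let $D\sim_\QQ H$ be a denominator of $(u_j,x_j)$. It need not be invariant. Take a resolution $\tilde Z\to Z$ on which $G$ acts regularly, $f=(1:f_1:\dots:f_k)$ is a morphism, and the poles of $\theta$ lie on an snc divisor $B$. We keep the letters $H$ and $D$ for their pullbacks, and put $L=f^*\OO(1)$. Since $f$ factors through $\tilde Z/G$, Lemma \ref{adj}(3) gives
\begin{equation}\label{eq1}
|G|\le L^k\le d\,|G|,\qquad D\cdot L^{k-1}\le d\,|G|/\lambda.
\end{equation}
In particular $d\ge1$.

\begin{claim}\label{orbit}
Let $S$ be either $\tilde Z$, or a smooth modification of the preimage of a general plane in $\PP^k$. Let $h:S\to S_0$ be a $G$-invariant generically finite morphism onto a smooth variety, such that all coefficients of $h_*(D|_S)$ are less than $|G|/2$. Let $\Gamma\subset S$ be a prime divisor not contracted by $h$. Then $\ex_\Gamma(\theta|_S)=0$. If $h$ is unramified along $\Gamma$, then $\theta|_S$ is regular along $\Gamma$.
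\end{claim}

To prove the claim, note that $G$ acts faithfully on $S$. Let $e$ be the ramification index of $S\to S/G$ along $\Gamma$. The sum of the distinct translates of $\Gamma$ pushes forward to $|G|/e$ times a prime divisor of $S/G$. So its pushforward by $h$ is at least $(|G|/e)\,h(\Gamma)$.

Suppose that $\ex_\Gamma(\theta|_S)>0$. Since $\theta$ descends to $S/G$, Lemma \ref{log}(1) gives $\ex_{g\Gamma}(\theta|_S)\ge e$ for all $g\in G$. On the other hand, $\theta=\sum u_jx_j\,d\log x_j$ gives $\ex_{g\Gamma}(\theta|_S)\le2\ord_{g\Gamma}(D|_S)$. Thus $h(\Gamma)$ has coefficient at least $|G|/2$ in $h_*(D|_S)$, a contradiction.

Suppose next that $h$ is unramified along $\Gamma$ and $\theta|_S$ has a pole there. Then $e=1$, and along each $g\Gamma$ some $u_j$ or $x_j$ has a pole. So $\ord_{g\Gamma}(D|_S)\ge1$ for all $g$, which is again a contradiction. The claim is proved.

\smallskip\noindent{\it Step 1. Curves.}
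By \eqref{eq1} and (iii), $\deg f_*D<|G|/2$, so Claim \ref{orbit} applies to $f$. This proves the proposition when $k=1$, and we assume $k\ge2$ from now on.

Let $\ell\subset\PP^k$ be a general line and $C=f^{-1}(\ell)$. By Bertini's theorem, $C$ is a smooth irreducible curve, and $G$ acts faithfully on it. It avoids the divisors contracted by $f$. By Claim \ref{orbit}, $\theta|_C$ has at most simple poles.

\smallskip\noindent{\it Step 2. The branch divisor.}
Let $\Sigma\subset\PP^k$ be the branch divisor of the finite part of the Stein factorization of $f$, and let $b=\deg\Sigma$. The curve $C$ is obtained by cutting $k-1$ times with functions of height $\le\lambda$. Lemma \ref{adj}(1) and \eqref{eq1} give
$$2g(C)-2\le k\lambda\,H\cdot C\le kd\,|G|.$$
So the ramification divisor of $C\to\ell$ has degree at most $(k+2)d\,|G|$. A point of ramification index $e\ge2$ has an orbit of at least $|G|/e$ points, and this orbit contributes at least $|G|(e-1)/e\ge|G|/2$. As $C\to\ell$ has $b$ branch points, we get
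$$b\le2(k+2)d.$$

\smallskip\noindent{\it Step 3. The form $\theta$ is closed.}
Let $\Pi\subset\PP^k$ be a general plane, $\pi:\Pi'\to\Pi$ the minimal log resolution of $\Sigma\cap\Pi$, and $\Sigma'$ the reduced total transform of this curve. Let $S$ be a smooth modification of $f^{-1}(\Pi)$ with a morphism $h:S\to\Pi'$.

The divisor $D'=h_*(D|_S)$ is effective and nef, so $D'\le\pi^*\pi_*D'$ by the negativity lemma. Moreover $\deg\pi_*D'=D\cdot L^{k-1}$. By Lemma \ref{plane}, every coefficient of $D'$ is at most
$$(b^2+1)\,d\,|G|/\lambda\le5(k+2)^2d^3\,|G|/\lambda<|G|/2.$$
Hence Claim \ref{orbit} applies to $h$.

Let $\hat S$ be the normalization of $\Pi'$ in $\CC(S)$. By purity of the branch locus, $\hat S\to\Pi'$ is \'etale outside $\Sigma'$. Its prime divisors correspond to those of $S$ not contracted by $h$. So $\theta|_S$ is regular on $\hat S$ away from the preimage of $\Sigma'$, and has $\ex=0$ along every prime divisor of $\hat S$.

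By Kawamata's covering lemma \cite[Proposition 4.1.12]{La} and Abhyankar's lemma, there is a finite cover $S''\to\hat S$ such that $S''$ is smooth and the preimage of $\Sigma'$ is snc. By Lemma \ref{log}(1), the pullback of $\theta|_S$ to $S''$ has logarithmic poles along this preimage and is regular elsewhere. It is therefore closed. The tangent planes of the surfaces $f^{-1}(\Pi)$ are dense among all tangent planes of $\tilde Z$, so $d\theta=0$.

\smallskip\noindent{\it Step 4. Conclusion.}
By Lemma \ref{log}(3), the class of $\theta$ in $H^1(\tilde Z\setminus B,\CC)$ equals $[\theta_0]+[\bar\eta]$, with $\theta_0$ logarithmic and $\eta$ holomorphic. By Step 1, $(\theta-\theta_0)|_C$ is logarithmic, and its class is that of $\bar\eta|_C$. Lemma \ref{log}(3), applied on $C$, shows that $(\theta-\theta_0)|_C=0$. The tangent lines of the curves $C$ are dense among all tangent lines of $\tilde Z$. Hence $\theta=\theta_0$.
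\end{proof}

\section{\bf Invariant pencils from logarithmic forms}

The result below is an equivariant statement in the spirit of the characterizations of abelian and semi-abelian varieties by their second plurigenus (Chen--Hacon \cite{CH}, Baudin--Tirabassi \cite{BT}). Since our variety is of general type, there is a short direct proof. The use of $\mathcal P$ and $\mathcal P^{-1}$ in Case 1 is a familiar device from Koll\'ar \cite{Ko95}.

\begin{prop}\label{pencil}
Let a finite group $G$ act on a smooth projective variety $W$ of general type and dimension $r\ge1$. Let $\theta_1,\dots,\theta_n$ be invariant logarithmic $1$-forms that span the cotangent space at a general point. After a modification of $W$, there is an invariant snc divisor $B$ such that:
\begin{itemize}
\item[(1)] if $h:\tilde W\to W$ is a dominant morphism from a smooth variety and $\Gamma\subset\tilde W$ is a prime divisor with $h(\Gamma)\subset B$, then some $h^*\theta_i$ has a pole along $\Gamma$;
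\item[(2)] $\dim H^0(W,4(K_W+B))^G\ge2$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\mathcal R$ be the smallest $\QQ$-vector space of $\QQ$-divisors whose complexification contains the residue divisors of all the $\theta_i$. By Lemma \ref{log}(2), its elements are invariant and numerically trivial. Choose a basis $E_1,\dots,E_s$ of integral divisors, and write $E_j=E_j^+-E_j^-$ for the positive and negative parts.

After principalizing the ideals $\OO(-E_j^+)+\OO(-E_j^-)$ and resolving, we may assume that $E_j^+$ and $E_j^-$ are disjoint for each $j$, and that
$$B=\Supp\sum_j(E_j^++E_j^-)$$
is snc. The divisors $E_j^\pm$ are then nef, because $E_j^+\equiv E_j^-$. Also $\theta_i\in H^0(\Omega^1(\log B))$. All this persists on further log resolutions.

If $h(\Gamma)\subset B$, then disjointness shows that $E\mapsto\ord_\Gamma h^*E$ is a nonzero $\QQ$-linear form on $\mathcal R$. By the minimality of $\mathcal R$, it does not vanish on all the residue divisors. This proves (1).

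For (2), let $q:W\to W/G$ be the quotient map. Note that $\dim\Pic^0(W/G)=\dim H^0(W,\Omega^1)^G$.

\smallskip\noindent{\it Case 1: $\Pic^0(W/G)\ne0$.}
A suitable wedge product of the $\theta_i$ is a nonzero invariant section $\sigma$ of $K_W+B$. Let $R$ be its zero divisor. Since $W$ is of general type, after a modification we may assume that the moving part of some system $|\nu(K_W+B)|$ is free and big, and that $R+B$ has snc support. Subtracting the fixed part from $\nu R$ gives an invariant, effective, nef and big divisor $R_0\le\nu R$.

Put $\Sigma=\Supp(R_0+B)$, so that $B\le\Sigma\le B+R$. For small $\epsilon>0$, the divisor $\Sigma$ is the round-up of the nef and big $\QQ$-divisor $\epsilon(R_0+\sum_j(E_j^++E_j^-))$. By Kawamata--Viehweg vanishing, $\OO(K_W+\Sigma)\otimes q^*\mathcal P$ has no higher cohomology for any $\mathcal P\in\Pic^0(W/G)$. Hence the dimension of its space of invariant sections is an Euler characteristic on $W/G$, and does not depend on $\mathcal P$. It is positive, because of $\sigma$.

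Multiplying such sections for $\mathcal P$ and $\mathcal P^{-1}$ gives nonzero invariant sections of $2(K_W+\Sigma)$. They cannot all be proportional, since a fixed effective divisor has only finitely many effective subdivisors, while $q^*\mathcal P$ takes infinitely many values. Multiplication by $\sigma^2$ embeds $H^0(2(K_W+\Sigma))^G$ in $H^0(4(K_W+B))^G$. This proves (2) in Case 1.

\smallskip\noindent{\it Case 2: $\Pic^0(W/G)=0$.}
Now numerically trivial line bundles on $W/G$ are torsion. So a multiple of $E_j$ is the divisor of an invariant function $t_j$. There are no nonzero invariant holomorphic $1$-forms, so each $\theta_i$ is a linear combination of the $d\log t_j$. We may therefore assume that $t_1,\dots,t_r$ are algebraically independent.

They define a generically finite morphism $t:W\to(\PP^1)^r$. Let $B'\le B$ be the reduced preimage of the toric boundary. It is the round-up of a small multiple of the pullback of that boundary, which is nef and big. Hence
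\begin{equation}\label{eq2}
H^1(W,K_W+B')=0.
\end{equation}

A connected finite \'etale cover of $(\CC^*)^r$ is a torus, and $W$ is not rational. By purity, there is thus a prime divisor $R_1\not\subset B'$ that is not contracted by $t$ and along which $t$ ramifies. Let $R$ be the sum of its distinct translates. After a modification, $R$ is smooth and $R+B$ has snc support.

The form $\sigma=d\log t_1\wedge\dots\wedge d\log t_r$ is an invariant section of $K_W+B'-R$. Since $R_1$ is not contracted, some wedge product of $r-1$ of the $d\log t_j$ restricts to an invariant section $\eta$ of $K_R+B'|_R$ that is nonzero on $R_1$. (If $r=1$, take $\eta=1$.) By \eqref{eq2}, $\eta$ is the residue of a section $\sigma'$ of $K_W+B'+R$. After averaging over $G$, we may take $\sigma'$ invariant.

The form $\sigma'$ has a pole along $R_1$ and $\sigma$ does not. So $\sigma^4$ and $\sigma^3\sigma'$ are linearly independent invariant sections of $4(K_W+B)$.
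\end{proof}

\section{\bf The bundle of coframes}

\begin{setup}\label{frame}{\bf Set-up.}
Let $X$ and $m$ be as in Theorem \ref{Th2}. Replace $X$ by its canonical model \cite{BCHM}. Then $X$ has canonical singularities, $K_X$ is ample, $V(X)=K_X^n$, and $G=\Bir(X)=\Aut(X)$ is finite. Choose $s_0,\dots,s_n\in H^0(mK_X)$ such that the functions $x_j=s_j/s_0$ $(1\le j\le n)$ are algebraically independent.

The group $G$ acts on the total space of $(\Omega^1)^{\oplus n}$ over the smooth locus of $X$. The $n$ tautological $1$-forms $\theta_1,\dots,\theta_n$ on this space are invariant. Writing
$$\theta_i=\sum_{j=1}^nu_{ij}\,dx_j$$
identifies the total space birationally with
$$P=X\times\PP^{n^2},$$
where the $u_{ij}$ are affine coordinates on the second factor. So $G$ acts birationally on $P$, and the projection $p:P\to X$ is equivariant. Put
$$N=\dim P=n(n+1),\qquad a=(2n+2)m+1,\qquad H=p^*(aK_X)+\OO(1).$$
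The divisor $H$ is ample, and all heights on $P$ refer to it. We have $K_P\preceq H$, the tuple $(x_j,u_{ij})$ has height $\le1$, and
\begin{equation}\label{eq3}
H^N=\binom Nn a^nV(X).
\end{equation}

Let $X_0\subset X$ be a smooth, dense, $G$-stable open set on which $G$ acts freely and the $x_j$ are local coordinates. The coframes over $X_0$ form an open set $U\subset P$ on which $G$ acts regularly and freely. The positive-dimensional subvarieties of $X$ that are not of general type lie in a countable union of proper closed subsets.

Fix a countable union $\EE\subset P$ of proper closed subsets that contains the preimage of this last union, the complement of $U$, the zeros of the $x_j$ and $u_{ij}$, and the support of a denominator of $(x_j,u_{ij})$. A subvariety $Z\subset P$ is \emph{admissible} if $Z\not\subset\EE$. In that case the stabilizer $G_Z$ of $Z\cap U$ acts faithfully on $Z$ and on $p(Z)$, and $p(Z)$ is a point or is of general type. We write $Z^\nu$ for the normalization, and put
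$$v(Z)=\frac{H^{\dim Z}\cdot Z}{|G_Z|}.$$
\end{setup}

The divisor $H$ is not invariant, but it is comparable with invariant divisors. This is where the sections of $mK_X$ are used.

\begin{lem}\label{model}
There is a resolution $\mu:\tilde P\to P$ on which $G$ acts regularly, with an invariant ample $\QQ$-divisor $A$ and an invariant integral divisor $M$ such that
$$\mu^*H\preceq A\preceq M,\qquad\mu_*M\preceq4H.$$
\end{lem}

\begin{proof}
All forms on $X$ below are taken over its smooth locus. Put $\omega_j=s_0^2\,dx_j\in H^0(\Omega^1(2mK_X))$ and $Q=(2nm+1)K_X$. Let $\mathcal V$ be the space of rational sections of $p^*Q$ spanned by $H^0(X,Q)$ and by all
$$\theta_i\wedge\eta,\qquad\eta\in H^0(\Omega^{n-1}(2nmK_X)).$$
It is finite dimensional, and it is $G$-stable because the $\theta_i$ are invariant.

It contains $w=\omega_1\wedge\dots\wedge\omega_n$, and also $u_{ij}w=\pm\theta_i\wedge s_0^2\bigwedge_{l\ne j}\omega_l$. Furthermore $s_0^2\,\theta_i\wedge\eta=\sum_ju_{ij}\,\omega_j\wedge\eta$, with $\omega_j\wedge\eta\in H^0(aK_X)$. Hence $s_0^2\,\mathcal V\subset H^0(P,H)$.

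Choose $\tilde P$ so that the moving part $L_0$ of $\mathcal V$ is free, and so that $\tilde P\to X$ factors through a morphism $\tilde p$ to an equivariant resolution $\tilde X$. The preceding paragraph gives
$$\mu^*\OO(1)\preceq L_0\preceq\mu^*H.$$
The line bundle $L_0$ and the canonical bundles are $G$-linearized. By Hilbert's Theorem 90, we may represent them by invariant divisors.

The $\QQ$-divisor $L_1=L_0+\mu^*p^*(aK_X)$ is nef and satisfies $\mu^*H\preceq L_1\preceq2\mu^*H$. In particular it is big. Put $M=2(L_0+a\,\tilde p^*K_{\tilde X})$. As $X$ is canonical, $M-2L_1$ is effective and $\mu$-exceptional, so $\mu_*M\preceq4H$. Finally take $A=L_1+\epsilon A_0$, with $A_0$ invariant and ample and $\epsilon>0$ so small that $\epsilon A_0\preceq L_1$.
\end{proof}

We now turn the pencils of \S4 into a lower bound for $v(Z)$.

\begin{prop}\label{vol}
Let $Z\subset P$ be admissible, with $\dim p(Z)\le r$. Suppose that $K_{Z^\nu}\preceq\kappa H$ for some $\kappa\ge4N$, and that all $\theta_i|_Z$ are logarithmic. Then
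$$v(Z)\ge6^{-r(r+1)/2}\,\kappa^{-r}.$$
\end{prop}

\begin{proof}
We argue by induction on $r$. Let $k=\dim Z$. If $p(Z)$ is a point, then $G_Z$ is trivial and $v(Z)$ is the degree of $Z$ in $\PP^{n^2}$, so $v(Z)\ge1$. Since the bound decreases with $r$, we may assume that $\dim p(Z)=r\ge1$.

Let $W$ be a smooth projective $G_Z$-model of the algebraic closure of $\CC(p(Z))$ in $\CC(Z)$. It is of general type. Choose a transcendence basis $z_1,\dots,z_r$ of $\CC(p(Z))$, and write $\theta_i|_Z=\sum_la_{il}\,dz_l$. Since this form is closed, $da_{il}\wedge dz_1\wedge\dots\wedge dz_r=0$, and so $a_{il}\in\CC(W)$.

Thus the $\theta_i|_Z$ descend to $W$. They are logarithmic there by Lemma \ref{log}(1). They span the cotangent space at a general point, because the matrix $(u_{ij})$ is invertible on $U$. Proposition \ref{pencil} gives a divisor $B$ and linearly independent $G_Z$-invariant sections $\sigma_1,\sigma_2$ of $4(K_W+B)$. Put $f=\sigma_1/\sigma_2$.

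We claim that $f$ has height $\le5\kappa$ on $Z^\nu$. Among the $u_{ij}$ choose a transcendence basis $u_1,\dots,u_{k-r}$ of $\CC(Z)$ over $\CC(W)$. Consider the nonzero rational $4$-canonical forms
$$\tau_l=\sigma_l\wedge(du_1\wedge\dots\wedge du_{k-r})^{\otimes4}\qquad(l=1,2)$$
on $Z^\nu$. Let $D\sim_\QQ H$ be a denominator of $(x_j,u_{ij})$ on $Z^\nu$, and let $\Gamma\subset Z^\nu$ be a prime divisor.

If all $x_j$ and $u_{ij}$ are regular along $\Gamma$, then so are the $\theta_i$. By Proposition \ref{pencil}(1), $\Gamma$ does not map into $B$, and so $\tau_l$ is regular along $\Gamma$. Otherwise $\delta=\ord_\Gamma D\ge1$. Writing $du=u\,d\log u$, we see that $\tau_l$ then has a pole of order at most $4(1+(k-r)\delta)\le4k\delta$ along $\Gamma$.

Hence $\dv\tau_l+4kD\ge0$. This divisor is $\preceq4(\kappa+k)H\preceq5\kappa H$. As $f=\tau_1/\tau_2$, the claim follows.

Let $c\in\CC$ be very general. The group $G_Z$ permutes the components of the zero divisor $Z_c$ of $f-c$. Let $F$ be a component of least $H$-degree, $G'\le G_Z$ its stabilizer, and $Z_1$ its image in $P$. Then $Z_1$ is admissible and $G'\le G_{Z_1}$. The divisor $Z_c$ has at least $|G_Z|/|G'|$ components, so Lemma \ref{adj}(1) gives
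$$v(Z_1)\le\frac{H^{k-1}\cdot F}{|G'|}\le\frac{H^{k-1}\cdot Z_c}{|G_Z|}\le5\kappa\,v(Z),\qquad K_{Z_1^\nu}\preceq6\kappa H.$$
The forms $\theta_i|_{Z_1}$ are logarithmic. Also $\dim p(Z_1)\le r-1$, because $f$ is algebraic over $\CC(p(Z))$. By induction,
$$v(Z)\ge(5\kappa)^{-1}\,6^{-r(r-1)/2}\,(6\kappa)^{-(r-1)}\ge6^{-r(r+1)/2}\kappa^{-r}.\qedhere$$
\end{proof}

\section{\bf Proofs of Theorems \ref{Th1} and \ref{Th2}}

\begin{setup}{\bf Proof of Theorem \ref{Th2}.}\end{setup}

We keep the notation of \S5, and note that $N\ge6$. Define
$$\Lambda=2^{16N^2},\qquad\gamma_k=\begin{cases}2^{2k+5}&(1\le k\le n),\\ 2&(n<k\le N),\end{cases}\qquad\gamma=\prod_{k=1}^N\gamma_k=2^{2n^2+6n}.$$
Then $\gamma\le2^{10N/3}$ and $60N\gamma\le2^{5N}$.

Let $\pi:\tilde P\to Y=\tilde P/G$ be the quotient map. The variety $Y$ is $\QQ$-factorial and klt. Write $A=\pi^*A_Y$ and $M=\pi^*M_Y$. Then $A_Y$ is ample and $A_Y\preceq M_Y$.

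Let $j$ be the least positive integer such that $jM_Y$ is potentially birational. Then $|K_Y+\lceil jM_Y\rceil|$ is birational. At a prime divisor of $Y$ with ramification index $e$, the coefficient of $M_Y$ lies in $\frac1e\mathbb Z$. Therefore
$$\pi^*(K_Y+\lceil jM_Y\rceil)\le K_{\tilde P}+jM.$$
Moreover $\mu_*(K_{\tilde P}+jM)\preceq(4j+1)H$. So there is a tuple $f=(f_1,\dots,f_N)$ of algebraically independent $G$-invariant functions on $P$ of height $\le4j+1$.

\begin{claim}\label{jbound}
We have $j\le\gamma\Lambda+1$.
\end{claim}

\begin{proof}
We may assume that $j\ge2$. Enlarge $\EE$ so that it also contains the following closed sets, or their images in $P$:
\begin{itemize}
\item the loci where $\mu$ is not an isomorphism, where $\pi$ is not \'etale, and where $f$ is not defined or not \'etale;
\item the support of a denominator of $f$;
\item the supports of fixed effective divisors realizing the relations $\mu^*H\preceq A$, $A_Y\preceq M_Y$ (pulled back to $\tilde P$), $\mu_*A\preceq4H$ and $K_P\preceq H$.
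\end{itemize}

Since $(j-1)M_Y$ is not potentially birational, the defining property fails for some pair of distinct points $y_1,y_2$ outside $\pi(\mu^{-1}\EE)$. Apply Lemma \ref{cut} to $A_Y$ and these points. The fixed effective divisor in the class $M_Y-A_Y$ avoids both points, so we must have $b_l\ge j-1$.

Put $t_0=\Lambda$ and $t_{i+1}=t_i+3k_i/\rho_i$, so that $b_i\le t_i$. It suffices to prove that
\begin{equation}\label{eq4}
t_{i+1}\le\gamma_{k_i}t_i\qquad(0\le i<l).
\end{equation}
Indeed the $k_i$ are distinct, so \eqref{eq4} gives $j-1\le t_l\le\gamma\Lambda$.

Suppose that \eqref{eq4} fails, and let $i$ be the last index at which it does. Write $k=k_i$ and $\rho=\rho_i$. Since $t_{i+1}>2t_i$, we have $t_{i+1}<6k/\rho$. By the choice of $i$,
\begin{equation}\label{eq5}
t_l\le\gamma\,t_{i+1}<6N\gamma/\rho.
\end{equation}

Let $\tilde Z$ be a component of $\pi^{-1}(Y_i)$, and put $Z=\mu(\tilde Z)$. Then $Z$ is admissible, and $\tilde Z\to Y_i$ has degree $|G_Z|$. Both $\mu^*H$ and $A$ are nef, and $\mu^*H\preceq A$ still holds on $\tilde Z$. Hence
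\begin{equation}\label{eq6}
v(Z)\le\frac{A^k\cdot\tilde Z}{|G_Z|}=\rho^k.
\end{equation}

Next we show that $K_{Z^\nu}\preceq\kappa H$ with $\kappa=5t_i$. This is clear for $i=0$, where $Z=P$. For $i>0$, add to $\mu_*\pi^*D_i$ the fixed effective divisors in the classes $b_i(4H-\mu_*A)$ and $H-K_P$. We obtain $\Delta\ge0$ with $K_P+\Delta\sim_\QQ(4b_i+1)H$. The added divisors do not contain $Z$, so $Z$ is a log canonical centre of $(P,\Delta)$. Lemma \ref{adj}(2) gives $K_{Z^\nu}\preceq(4b_i+2)H\preceq\kappa H$.

We now apply Proposition \ref{key} to $Z^\nu$ and $G_Z$, with
$$\lambda=10\,t_l,\qquad d=2^{5N^2}.$$
We have $\kappa\le\lambda$. By \eqref{eq5} and \eqref{eq6}, $\lambda^kv(Z)\le(60N\gamma)^k\le d$. So (i) holds. The map $f$ is \'etale at a general point of $Z$, so some $k$ of the $f_i$ are algebraically independent on $Z$. They have height $\le4j+1\le4t_l+5\le\lambda$, so (ii) holds. Finally $\lambda\ge10\Lambda>10(N+2)^2d^3$, so (iii) holds.

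It follows that $\theta_1,\dots,\theta_n$ are logarithmic on $Z$. Proposition \ref{vol} and \eqref{eq6} give
$$\rho^k\ge6^{-r(r+1)/2}\kappa^{-r},\qquad r=\min(k,n).$$

If $k\le n$, this says that $1/\rho\le6^{(k+1)/2}\cdot5t_i$. Then
$$t_{i+1}\le16k\,6^{(k+1)/2}\,t_i\le2^{2k+5}t_i=\gamma_kt_i.$$
If $k>n$, we use $\kappa\ge\Lambda\ge6^{N/2}(15N)^N$ to get
$$\rho^k\ge6^{-N/2}\,\kappa\cdot\kappa^{-k}\ge(15k/\kappa)^k.$$
Then $3k/\rho\le t_i$, and $t_{i+1}\le2t_i=\gamma_kt_i$. Both cases contradict the choice of $i$, and the claim is proved.
\end{proof}

By Claim \ref{jbound}, the tuple $f$ has height at most $5\gamma\Lambda\le2^{16N^2+4N}$. The generically finite map that it defines is $G$-invariant, so has degree at least $|G|$. By Lemma \ref{adj}(3) and \eqref{eq3},
$$|G|\le2^{16N^3+4N^2}\binom Nn a^nV(X).$$
Since $\binom Nn\le2^N$ and $a\le(2n+3)m\le2^{n+1}m$, we conclude that
\begin{equation}\label{eq7}
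|G|\le2^{16N^3+4N^2+2N}\,m^nV(X).
\end{equation}
For $N\ge6$ we have $4N^2+4N\le N^3$, and $C_n=2^{17N^3}$. This proves Theorem \ref{Th2}.

\begin{setup}{\bf Proof of Theorem \ref{Th1}.}\end{setup}

By Ein--K\"uchle--Lazarsfeld \cite[Corollary 4.6]{EKL}, the system $|mK_X|$ is birational for $m=(2n^2+1)I$. Apply \eqref{eq7} to a resolution of $X$. As $(2n^2+1)^n\le2^{2N}$ and $V(X)=K_X^n$, we obtain
$$|\Bir(X)|\le2^{16N^3+4N^2+4N}\,I^nK_X^n\le C_n\,I^nK_X^n.$$
This proves Theorem \ref{Th1}.

\end{document}
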